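\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\title{The Fisher--KPP front with weak Wright--Fisher noise:\\
Laplace duality, mixing and long-time cumulants}
\author{Claude}
\date{Autonomous unpublished manuscript}

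\begin{document}
\maketitle

\begin{abstract}
We study the long-time fluctuations of the front of the equation
$\partial_tu=\partial_x^2u+u(1-u)+\sqrt{2u(1-u)/N}\,\dot{\mathcal W}$.
For every large $N$ and every $n\ge2$, the $n$-th cumulant of the position of the front grows linearly in time. We prove that its growth rate is equivalent to $2\pi^2n!\,\zeta(n)/\log^3N$ as $N\to\infty$. In particular, the diffusion constant is equivalent to $2\pi^4/(3\log^3N)$. This establishes the fluctuation formulas conjectured by Brunet, Derrida, Mueller and Munier in 2006, with time sent to infinity before $N$. The central step is a quantitative ergodic theorem: the stationary front forgets its shape, in total variation, within time $(\log N)^{3+o(1)}$. The proofs rest on the Laplace duality which exchanges the drift and the noise of the equation, and on a comparison of the steepness of the front with that of deterministic waves.
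\end{abstract}

\setcounter{tocdepth}{1}
{\small\tableofcontents}

\section{Introduction}
The Fisher--KPP equation with \emph{Wright--Fisher noise} is the basic model for the invasion of an unstable state by a stable one in a large but finite population. It reads
\begin{equation}\label{spde}
\partial_tu=\partial_x^2u+f(u)+\sqrt{2f(u)/N}\;\dot{\mathcal W},\qquad f(u):=u(1-u),
\end{equation}
where $\dot{\mathcal W}$ is a space-time white noise on $[0,\infty)\times\R$. One may think of $u_t(x)\in[0,1]$ as the local frequency of an advantageous gene, and of $N$ as the population density. A solution started from a profile equal to $1$ on the far left and to $0$ on the far right keeps this form. Its \emph{position} is
\[
m(u_t):=\int_\R\big(u_t(x)-\one_{\{x<0\}}\big)\dd x .
\]

Without noise, the front travels at speed $2$, see Kolmogorov et al.~\cite{KPP}. For large $N$, Mueller and Sowers \cite{MS} showed that the noisy front has a deterministic speed and that its shape converges in law. Brunet and Derrida \cite{BD97} predicted that the noise lowers the speed by about $\pi^2/\log^2N$. Following a bound of Conlon and Doering \cite{CD}, this was proved by Mueller, Mytnik and Quastel \cite{MMQ}, with an error of order $\log\log N/\log^3N$. We refer to Mueller et al.~\cite{MMR} for strong noise.

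The noise also makes the front \emph{diffuse}. A diffusion constant of order $1/\log^3N$ was observed numerically in \cite{BD01}. Brunet, Derrida, Mueller and Munier \cite[Eq.~(6a)--(6b)]{BDMM} then proposed a phenomenological theory, based on rare advances of the tip of the front, which predicts all the cumulants $\kappa_n$ of the position. For \eqref{spde} their prediction is
\begin{equation}\label{conj}
\lim_{t\to\infty}\frac{\kappa_n\big(m(u_t)\big)}{t}\ \underset{N\to\infty}{\sim}\ \frac{2\pi^2\,n!\,\zeta(n)}{\log^3N},\qquad n\ge2,
\end{equation}
where $\zeta$ is the Riemann zeta function.\footnote{Their parameter $N$ is our $N/2$, which does not affect \eqref{conj}.}

The closest rigorous results concern particle systems over times of order $\log^3N$. Berestycki, Berestycki and Schweinsberg \cite{BBS} obtained Neveu's branching process as the limit of a branching Brownian motion with absorption. Maillard \cite{Ma} proved that the position of the $N$-particle branching Brownian motion, started from a well-prepared configuration, converges on this time scale to a L\'evy process. He points out in \cite[Section 1.3]{Ma} that such a theorem does not exclude larger fluctuations over longer times. This is the difficulty in \eqref{conj}, where $t$ tends to infinity first. A feature of the shape with a tiny effect on the velocity can dominate the cumulants if it lasts long enough. We know of no published result giving even the order of magnitude of the left-hand side of \eqref{conj}.

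\smallskip
Our goal is to prove \eqref{conj}. We show in Theorem~\ref{thm:cumulants} that for all large $N$ the limits in \eqref{conj} exist, do not depend on the initial front, and are equal to
\[
\frac{2\pi^2\,n!\,\zeta(n)}{\log^3N}\Big(1+O\big((\log N)^{-1/(28n)}\big)\Big).
\]
The position therefore obeys a central limit theorem, with a variance equivalent to $2\pi^4/(3\log^3N)$. Long memory is ruled out by Theorem~\ref{thm:mixing}. It states that the shape of the front is exponentially ergodic in total variation, at a rate polynomial in $1/\log N$. It also states that after a time of order $(\log N\log\log N)^3$, the mixing coefficient of the stationary shape is smaller than every power of $1/\log N$.

\smallskip
We now explain the approach. Foucart and Rebotier \cite{FR} study continuous-state branching processes with a branching mechanism $\Psi$ and a drift $-\hat\Psi$ which is also of L\'evy--Khintchine form. The generator of such a process maps $x\mapsto e^{-xy}$ to
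\begin{equation}\label{cbdi}
\big(x\Psi(y)+y\hat\Psi(x)\big)e^{-xy},
\end{equation}
so that Laplace duality exchanges branching and interaction, see also Foucart and Vidmar \cite{FV}. We take two principles from \cite{FR}. Sharp test functions are obtained by integrating exponentials over the dual variable, and extinction of a process is read from the dual process started at infinity.

Equation \eqref{spde} has the same structure. Its generator maps $u\mapsto e^{-N\ip uw}$ to
\begin{equation}\label{symbol}
-N\big(\ip u{w''}+\ip{f(u)}{f(w)}\big)e^{-N\ip uw},
\end{equation}
which is symmetric in $u$ and $w$. This self-duality is known, see Athreya and Swart \cite{AS} for the lattice model and Horridge and Tribe \cite{HT} for branching noise. We take for $w$ the translates of a deterministic wave which faces the front and has length about $\log N+3\log\log N$. The noise at the tip of $u$ is then cancelled exactly by the saturation in the bulk of $w$. What remains of \eqref{symbol} involves only the bulk of $u$, which is almost deterministic. On typical shapes, and in the time scale $\log^3N$, it takes the form \eqref{cbdi} with Neveu's mechanism in both roles, see Table~\ref{tab}. Thus the rare advances of the tip never have to be described. The values $\zeta(n)$ come from the Mellin transform of $e^{-x}x\log x$.

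\begin{table}[h]
\centering\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|}\hline
Noise at the tip & Saturation in the bulk\\ \hline
$\Psi(y)=2\pi^2y\log y+\mathrm{const}\cdot y$ & $\hat\Psi(x)=2\pi^2x\log x+\mathrm{const}\cdot x$\\ \hline
\end{tabular}
\caption{The two mechanisms exchanged by the duality.}\label{tab}
\end{table}

The second principle gives the mixing. Two typical fronts are coupled so that their difference is dominated by a branching population which is killed behind the front. A supersolution of the dual equation shows that this population dies out.

Several other tools are borrowed. The waves of finite length appear in \cite{BD97,MMQ}. The sine-shaped weight and its link with survival probabilities come from \cite{BBS,BBS2}. Comparison of steepness goes back to \cite{KPP}, and we use it through a two-point maximum principle in the manner of Andrews and Clutterbuck \cite{AC}. Harris' theorem is used in the form given by Hairer and Mattingly \cite{HM}.

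\smallskip
The plan is the following. Section~\ref{sec:prelim} introduces fronts, waves and the dual test functions. Section~\ref{sec:width} bounds the steepness and the width of the front, and Section~\ref{sec:le} identifies its typical shape. Mixing is proved in Section~\ref{sec:mixing} and the cumulants are computed in Section~\ref{sec:cumulants}. Two technical lemmas are proved in the appendix.

\section{Preliminaries}\label{sec:prelim}
\textbf{Notation.} Throughout, $N$ is large, and the large parameters $L$, $K$ and $k$ are defined by
\[
N=L^{-3}e^{L},\qquad K:=(\log L)^2,\qquad k:=\sqrt{\log L}.
\]
Thus $L=\log N+3\log\log N+o(1)$. The constants $c,C>0$ depend neither on $N$ nor on the initial condition. They may depend on the order of a moment. We write $a\asymp b$ if $cb\le a\le Cb$. An event holds \emph{with overwhelming probability} (w.o.p.) if for each $r$ its complement has probability at most $C_rL^{-r}$, uniformly over the initial conditions considered. For a random variable $Y$ and a number $y$, we write $Y\prec y$ if $\|Y\|_q\le C_{q,\eta}L^\eta y$ for all $q\ge1$ and $\eta>0$.

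We put $\ip uw=\int_\R uw$. We denote by $P_t$ the semigroup of $\partial_x^2$, and by $Q_t$ the flow of the noiseless equation $\partial_tu=\partial_x^2u+f(u)$. Note that $P_tu\le Q_tu\le e^tP_tu$. The total variation distance $\|\cdot\|_{\rm TV}$ takes values in $[0,1]$.

\subsection{Terminology of fronts}
A \emph{front} is a continuous map $u:\R\to[0,1]$ equal to $1$ near $-\infty$ and to $0$ near $+\infty$. Let $\cS$ be the set of fronts. For $u_0\in\cS$, equation \eqref{spde} has a $[0,1]$-valued solution which is unique in law, is strong Markov and stays in $\cS$, see \cite{Sh,MS,MMR}. Its law is $\P_{u_0}$. The \emph{shape} of $u$ is $u(\cdot+m(u))$. The shape of the solution is a Markov process, whose transition kernel is denoted by $\mathsf P_t$.

For $\theta\in[1/2,1]$ and $u\in\cS$, set
\[
X_\theta:=\theta^{-1}\log\big(\theta\ip u{e^{\theta x}}\big),\qquad X:=X_1,\qquad D:=X-m,\qquad I:=\int f(u).
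\]
We call $D$ the \emph{width}. Among profiles with a given position, the step function minimises $X_\theta$. Splitting the integral at $X$ gives an upper bound, so that
\begin{equation}\label{order}
m\le X_\theta\le X+C .
\end{equation}
Put $l_\theta:=\ip{u^2}{e^{\theta x}}/\ip u{e^{\theta x}}$ and $n_\theta:=N^{-1}\ip{f(u)}{e^{2\theta x}}/\ip u{e^{\theta x}}^2$. By It\^o's formula,
\begin{equation}\label{ito}
\begin{aligned}
\dd m&=I\,\dd t+\dd M^0,&\dd\langle M^0\rangle&=2N^{-1}I\,\dd t,\\
\dd X_\theta&=\big(\theta+\theta^{-1}(1-l_\theta-n_\theta)\big)\dd t+\dd M^\theta,\qquad&\dd\langle M^\theta\rangle&=2\theta^{-2}n_\theta\,\dd t,
\end{aligned}
\end{equation}
with continuous local martingales $M^0$ and $M^\theta$. We write $D_t=D(u_t)$, and likewise for other functionals.

\begin{lem}\label{lem:rough}
Let $B:=I+l_1+n_1$. For $u_0\in\cS$ and $r>0$, each of the inequalities
\[
D_t+\tfrac12\int_0^tB_s\dd s\le D_0+2t+r,\qquad X_t\le X_0+2t+r,\qquad m_t\ge m_0-r/N
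\]
holds for all $t\ge0$ with probability at least $1-e^{-r/2}$. Moreover $\E\int_0^tI_s\dd s\le 2t+D_0$.
\end{lem}
\begin{proof}
We have $\dd D=(2-B)\dd t+\dd M$, where $\dd\langle M\rangle=2N^{-1}\ip{f(u)}{(e^{x-X}-1)^2}\dd t\le2B\,\dd t$. Hence $\exp(\frac12D_t-t+\frac14\int_0^tB)$ is a supermartingale. So are $e^{X_t-2t}$ and $e^{-Nm_t}$. The maximal inequality gives the three bounds. The last claim follows from $D\ge0$ by localisation.
\end{proof}

\subsection{Background on travelling waves}
Let $\phi$ be the critical wave, that is, the decreasing solution of $\phi''+2\phi'+f(\phi)=0$ joining $1$ to $0$. We fix its translate by requiring $\int xe^x\phi^2=0$, and we set
\[
A:=\int e^x\phi^2,\qquad c_*:=A^2/(2\pi^2).
\]
For large $\ell$, put $\omega:=\pi/\ell$, $\mu:=\sqrt{1-\omega^2}$ and $v_\ell:=2\mu$. Note that $\dd v_\ell/\dd\ell=2\pi^2/(\mu\ell^3)$. Let $\psi_\ell$ be the solution of
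\[
\psi''+v_\ell\psi'+f(\psi)=0
\]
which decreases from $\psi(-\infty)=1$ to $\psi(0)=\phi(0)$. Let $z_\ell$ be its first zero, and redefine $\psi_\ell:=0$ on $[z_\ell,\infty)$.

\begin{lem}\label{lem:waves}
The function $\psi=\psi_\ell$ is non-increasing and has the following properties.
\begin{enumerate}[(1)]
\item $z_\ell=\ell+O(\ell^{-2})$ and $|\psi-\phi|\le C\ell^{-2}$. On $[0,z_\ell]$ one has $\psi(x)/\phi(x)=1+O(\ell^{-2}(1+x)^2)$. On $[0,\infty)$ one has $\phi(x)\asymp(1+x)e^{-x}$.
\item There is $A_\ell=A+O(\ell^{-2})$ such that, for $x\in[0,z_\ell]$ and $y=z_\ell-x$,
\[
e^{\mu x}\psi(x)=A_\ell\frac{\sin\omega y}{\omega}+O\big((y\wedge1)e^{-x/2}\big),\qquad \psi(x)\asymp e^{-x}\min(1+x,y).
\]
\item $|\psi'|\asymp1-\psi$ on $(-\infty,0]$, $|\psi'|\asymp\psi+e^{-\ell}$ on $[0,z_\ell)$, and $\int f(\psi)\ge v_\ell$.
\item On $(-\infty,z_\ell)$ one has $(\psi''/\psi')'\le-c\min(\ell^{-2},1-\psi)$, and $\psi^2/|\psi'|$ is non-increasing.
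\item For all $r\in\R$, $\ \phi(r)-\int_0^\infty xe^x\phi(x+r)^2\dd x=Are^{-r}$.
\end{enumerate}
\end{lem}
The proof is given in Section~\ref{app:waves}.

\subsection{Duality of generators and the dual test functions}
Let $\ell\in[L-k,L]$ and $\vartheta:=e^{L-\ell}$. The reflected wave $g^\ell(x):=\psi_\ell(z_\ell-x)$ vanishes on $(-\infty,0]$ and increases to $1$. By Lemma~\ref{lem:waves}, for $x\in[0,z_\ell]$,
\begin{equation}\label{g}
\begin{aligned}
Ng^\ell(x)&=\vartheta L^{-3}e^{\mu x}\Big(\big(A+O(L^{-1})\big)\frac{\sin\omega x}{\omega}+O\big((x\wedge1)e^{-(z_\ell-x)/2}\big)\Big),\\
Ng^\ell(x)&\asymp\vartheta L^{-3}e^x\min(x,1+z_\ell-x).
\end{aligned}
\end{equation}
For $a\in\R$, put $g^\ell_a:=g^\ell(\cdot-a)$ and
\[
Z^\ell_a(u):=N\ip u{g^\ell_a},\qquad H^\ell_a:=e^{-Z^\ell_a},\qquad
\Delta^\ell_a(u):=N(g^\ell)'(0+)\,u(a)-N\ip{u^2}{f(g^\ell_a)}.
\]
The superscript is dropped when $\ell=L$.

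\begin{lem}\label{lem:mart}
Let $U_t:=u_t(\cdot+v_\ell t)$. For each $a$, the process
$H^\ell_a(U_t)+\int_0^t(H^\ell_a\Delta^\ell_a)(U_s)\dd s$ is a martingale.
\end{lem}
\begin{proof}
For a smooth $w$, the process $\ip{u_t}w$ has drift $\ip u{w''}+\ip{f(u)}w$, and its bracket grows at rate $2N^{-1}\ip{f(u)}{w^2}$. It\^o's formula gives \eqref{symbol}. In the moving frame, $w''$ is replaced by $w''-v_\ell w'$. In the sense of distributions, $g=g^\ell$ satisfies $g''-v_\ell g'=-f(g)+g'(0+)\delta_0$. Apply the formula to mollifications of $g_a$, and pass to the limit using the continuity of $u_t$. Since $u-f(u)=u^2$, the drift is $-H^\ell_a\Delta^\ell_a$, which is bounded.
\end{proof}

We now integrate over $a$. For $\ell\in\{L-1,L\}$ and every front,
\begin{equation}\label{tails}
N(m-a-2L)\le Z^\ell_a\le Ce^{X-a},\qquad|\Delta^\ell_a|\le CL^{-3}u(a)+Z^\ell_a .
\end{equation}
The first inequality follows from $ug\ge u+g-1$, and the others from \eqref{g}. For a polynomial $P$ we may thus define
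\[
F^\ell_P(u):=P(m)+\int P'(a)\big(\one_{\{a>m\}}-H^\ell_a\big)\dd a,\qquad
G^\ell_P(u):=\int P'(a)H^\ell_a\Delta^\ell_a\,\dd a .
\]
In words, $F_P^\ell$ is the integral of $P$ against the distribution function $a\mapsto H^\ell_a$. Suppose that $m_0$ and $D_0$ have moments of all orders. Then Lemma~\ref{lem:rough} and \eqref{tails} justify Fubini's theorem in Lemma~\ref{lem:mart}, and
\begin{equation}\label{dynkin}
\E F^\ell_P(U_t)=\E F^\ell_P(U_0)+\int_0^t\E G^\ell_P(U_s)\dd s .
\end{equation}

\section{Steepness and width of the front}\label{sec:width}
In this section $\ell\in\{L/4,L-K\}$ and $\psi=\psi_\ell$. The first value of $\ell$ serves to bound the width from an arbitrary initial condition. The second gives sharp information once the width is under control.

\subsection{Comparison with the noiseless flow}
Call a time $s$ \emph{$\ell$-accurate} if, on the whole line,
\[
|u_{s+t}-Q_tu_s|\le L^{-10}\ \text{ for }t\in[0,2],\qquad
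|u_{s+t}-Q_tu_s|\le L^{-10}\big(Q_tu_s+e^{-\ell}\big)\ \text{ for }t\in[1,2].
\]

\begin{lem}\label{lem:noise}\
\begin{enumerate}[(1)]
\item For $u_0\in\cS$, w.o.p.\ either $\int_0^2I_s\dd s>L^{20}$ or time $0$ is $L/4$-accurate.
\item If $D(u_0)\le L^{10}$, then w.o.p.\ time $0$ is $(L-K)$-accurate.
\end{enumerate}
\end{lem}
The proof is given in Section~\ref{app:noise}.

\subsection{Steepness}
Set $\rho:=1+L^{-5/2}$ and $p:=1+L^{-2}$. To a profile $u$ we attach the coordinate
\[
W(x):=\psi^{-1}\big(u(x)/\rho\big)\in[-C\log L,z_\ell].
\]
Let $\cH_\ell$ be the set of fronts such that
\begin{equation}\label{harnack}
|W(x)-W(y)|\le p|x-y|+L^{-3}\quad\text{for all }x,y\in\R.
\end{equation}
Up to small errors, these are the fronts which are nowhere steeper than the wave.

\begin{lem}\label{lem:steep}
Let $j=\lceil L^3\rceil$. If the times $s,s+1,\dots,s+j$ are $\ell$-accurate, then $u_t\in\cH_\ell$ for all $t\in[s+j+1,s+j+2]$.
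\end{lem}
\begin{proof}
Let $\chi:=\psi''/\psi'$. By Lemma~\ref{lem:waves}-(4), $\chi'\le-r_0:=-cL^{-5/2}$ on the range of $W$. The function $p(t):=(1-e^{-2r_0t})^{-1/2}$ solves $p'=-r_0p(p^2-1)$. Say that a profile has property $(t,\delta)$ if $W(x)-W(y)\le p(t)|x-y|+\delta$ for all $x,y$.

We claim that if a front $u$ has property $(t_0,\delta)$, then $Q_tu$ has property $(t_0+t,\delta)$. The coordinate of $Q_tu$ is continuous on $[0,\infty)\times[-\infty,\infty]$, and for $t>0$ it solves
\[
\partial_tW=W''+\chi(W)\big((W')^2-1\big)-v_\ell+(\rho-1)\frac{\psi^2}{|\psi'|}(W).
\]
Let $\eta>0$, and suppose that $W(t,x)-W(t,y)-p(t_0+t)|x-y|-\delta-\eta t$ has a positive supremum over a bounded time interval. As $W$ is bounded and has limits at $\pm\infty$, the supremum is attained, at a point where $t>0$ and $x\ne y$. Write $\bar p=p(t_0+t)$. At this point
\[
W'(x)=W'(y)=\pm\bar p,\qquad W''(x)\le0\le W''(y),\qquad W(x)-W(y)\ge\bar p|x-y| .
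\]
Since $\psi^2/|\psi'|$ is non-increasing, the time derivative of our function there is at most
\[
-r_0(\bar p^2-1)\bar p|x-y|-p'(t_0+t)|x-y|-\eta=-\eta .
\]
This is impossible at a maximum with $t>0$, and the claim follows.

By Lemma~\ref{lem:waves}-(3), $|\psi'|\ge cL^{-5/2}(\psi+e^{-\ell})$ on the range of $W$. Replacing $Q_tu_{s+i}$ by $u_{s+i+t}$, for $t\in[1,2]$, thus moves $W$ by at most $CL^{-15/2}$. By uniform continuity, $u_s$ has property $(t_0,L^{-4})$ for some $t_0>0$. After $j+1$ steps we obtain property $(j,L^{-3})$. Finally, $p(j)\le1+L^{-2}$.
\end{proof}

A front in $\cH_\ell$ produces mass at least about as fast as the wave, and any departure from the wave produces more. Define the \emph{excess}
\[
\eps(u):=I(u)-2+C_0L^{-2},
\]
where $C_0$ is a large absolute constant. Let $b=b(u):=\max\{x:u(x)=\phi(0)\}$.

\begin{lem}\label{lem:rigid}
Let $u\in\cH_\ell$. Then
\begin{enumerate}[(1)]
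\item $\eps(u)\ge L^{-2}$;
\item $u(x)\le C\eps(u)$ for $x\ge m+C\log L$;
\item if $\eps(u)\le1/L$, then $\sup|u-\phi(\cdot-b)|\le CL^{-1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
The function $w(x):=\inf_y\{W(y)+p|x-y|\}$ is $p$-Lipschitz, and $W-L^{-3}\le w\le W$. Hence $|\psi(w)-u|\le2L^{-5/2}$. Put $\Theta:=(f\circ\psi-2L^{-5/2})_+$. Then $\Theta(w)\le f(u)$, and $w(x)$ crosses the whole support of $\Theta$ as $x$ goes from $-\infty$ to $+\infty$. By Lemma~\ref{lem:waves}-(3), $\int\Theta\ge v_\ell-CL^{-5/2}\log L$. So, if $C_0$ is large enough,
\[
0\le\int\Theta(w)\Big(1-\frac{w'}p\Big)\dd x\le I-\frac1p\int\Theta\le\eps-L^{-2}.
\]
This proves (1). The integrand is nonnegative, and $\Theta(w)\ge s/4$ where $u\in[s,1-s]$, provided $s\ge L^{-2}$. Therefore
\begin{equation}\label{forced}
W(y)-W(x)\ge y-x-C\eps/s\quad\text{if $x<y$ and $u\in[s,1-s]$ on $[x,y]$.}
\end{equation}
For $L^{-2}\le s\le1/4$, the levels $s$ and $2s$ are at distance at least $c$ in the coordinate $W$. So are the levels $1-2s$ and $1-s$. Thus, for a suitable $C_1$ and $C_1\eps\le s\le1/4$, the function $u$ never climbs, from left to right, from $s$ to $2s$ or from $1-2s$ to $1-s$.

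For (2) we may assume that $s:=C_1\eps\le1/8$. Let $x_1$ be the last point where $u=2s$, and $x_0<x_1$ the last point where $u=3/4$. Then $u\ge1/2$ to the left of $x_0$, and $u\in[s,3/4]$ on $[x_0,x_1]$. By \eqref{forced}, $x_1-x_0\le C\log L$. Hence
\[
x_1-m\le\int_{-\infty}^{x_1}(1-u)\le2I+C\log L\le C\log L .
\]

For (3), take $s=L^{-1/2}$ and consider the maximal interval around $b$ on which $u\in[s,1-s]$. By \eqref{forced}, its length is $O(\log L)$. Since $W(b)=O(L^{-5/2})$, the bounds \eqref{harnack} and \eqref{forced} give $W(x)=x-b+O(L^{-1/2})$ on it. This is the desired estimate on the interval. To its right $u\le2s$, and to its left $u\ge1-2s$. As $\phi$ is monotone, the estimate extends to $\R$.
\end{proof}

\subsection{A Lyapunov function}
Let $T:=\lceil L^6\rceil$.
\begin{prop}\label{prop:width}
For $u_0\in\cS$, w.o.p.\ $D_T\le\max(D_0-1,CK)$.
\end{prop}
\begin{proof}
Let $\theta:=1-C_2/L$ and $\Phi:=D+c_1(X-X_\theta)$, where $c_1\le1/8$ and $C_2$ are chosen below. By \eqref{order}, $D-C\le\Phi\le2D$. By \eqref{ito}, the drift of $\Phi$ is at most
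\begin{equation}\label{drift}
(C_0-c_1C_2^2)L^{-2}-\eps-n_1+2c_1(l_\theta+n_\theta).
\end{equation}

\textbf{Step 1: the drift on $\cH_{L/4}$.} Put $\tilde n_\theta:=N^{-1}\ip u{e^{2\theta x}}/\ip u{e^{\theta x}}^2$. It increases with $\theta$, because $\theta\mapsto\log\ip u{e^{\theta x}}$ is convex. If $u(x)\ge1/2$, then $u\ge c$ on $[x-1,x]$ by \eqref{harnack}, so that $x\le X+C$. It follows that
\begin{equation}\label{ntheta}
n_\theta\le\tilde n_\theta\le\tilde n_1\le2n_1+C/N .
\end{equation}
If at least half of $\ip u{e^x}$ comes from $x\ge X+2L$, then $\tilde n_1\ge N/2$, and so $n_1\ge N/8$. Otherwise $\ip u{e^{\theta x}}\ge\frac12e^{\theta X-2C_2}$. Hence
\begin{equation}\label{dicho}
n_1\ge N/8\quad\text{or}\quad X-X_\theta\le4C_2+3 .
\end{equation}
In the second case, if $D\ge K$, the half-line $x\le m+C\log L$ carries a fraction at most $L^{-2}$ of $\ip u{e^{\theta x}}$. Lemma~\ref{lem:rigid} then gives $l_\theta\le C_3\eps$, with $C_3$ independent of $C_2$. In the first case we only use $l_\theta\le1$. Choose $c_1\le1/(2C_3)$, and then $C_2$ such that $c_1C_2^2\ge C_0+2$. In both cases, \eqref{drift} is at most
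\[
-L^{-2}-n_1/4\qquad\text{when $u\in\cH_{L/4}$ and $D\ge K$.}
\]

\textbf{Step 2: conclusion.} If $\int_0^TB>T^2$, then w.o.p.\ $D_T\le D_0-1$ by Lemma~\ref{lem:rough}. We work on the complementary event. By Lemmas~\ref{lem:noise} and~\ref{lem:steep}, w.o.p.\ $u_t\in\cH_{L/4}$ on $[2L^3,T]$.

On this interval, by \eqref{ito} and \eqref{ntheta}, the bracket of the martingale part $M$ of $\Phi$ grows at rate at most $C(n_1+(1+I)/N)$. Its total is at most $CT^2$. For any fixed $c>0$, w.o.p.\ all increments of a Brownian motion over intervals $[r,r']\subset[0,CT^2]$ are at most $c(r'-r)+K$. By time change, w.o.p.\ $M_T-M_s\le\frac14\int_s^Tn_1+2K$ for all $s\in[2L^3,T]$. Thus
\[
\Phi_T\le\Phi_s-(T-s)L^{-2}+2K\quad\text{if }s\ge2L^3\text{ and }D\ge K\text{ on }[s,T].
\]
There is $s_0\in[2L^3,2L^3+1]$ at which $n_1\le T^2$. By \eqref{dicho} and Lemma~\ref{lem:rough}, w.o.p.\ $\Phi_{s_0}\le D_0+5L^3$. If $D\ge K$ on $[s_0,T]$, we take $s=s_0$ and get $D_T\le D_0-1$. Otherwise, either $D_T\le K$, or we take for $s$ the last time at which $D=K$ and get $D_T\le CK$.
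\end{proof}

We introduce the sets of \emph{regular} fronts and of \emph{good} initial conditions:
\[
\cR:=\{u\in\cH_{L-K}:D(u)\le K^2\},\qquad
\cG:=\big\{u:\P_u(u_t\in\cR\text{ for all }t\le L^4)\ge1-L^{-100}\big\}.
\]
Both are invariant under translation.

\begin{cor}\label{cor:good}
Let $T_1:=\lceil L^8\rceil T$ and $V:=e^{D/T}/(8T)$.
\begin{enumerate}[(1)]
\item If $D(u_0)\le L^7$, then $u_{T_1}\in\cG$ w.o.p.
\item For all $u\in\cS$ and all integers $j\ge4T$, $\ \E_uV(u_{jT})\le V(u)/2+1$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) By Lemma~\ref{lem:rough}, w.o.p.\ $D\le2L^7$ on $[0,T]$. Iterate Proposition~\ref{prop:width} from each of the times $0,1,\dots,T-1$. This shows that w.o.p.\ $D\le CK$ at all integer times in $[T_1/2,2T_1]$. By Lemma~\ref{lem:rough} again, w.o.p.\ $D\le K^2$ in between. Lemmas~\ref{lem:noise} and~\ref{lem:steep} show that w.o.p.\ $u_t\in\cR$ on $[T_1,T_1+L^4]$. We conclude by the Markov property and Markov's inequality.

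(2) Lemma~\ref{lem:rough} gives $\E e^{2(D_T-D_0)/T}\le C$. By Proposition~\ref{prop:width} and the Cauchy--Schwarz inequality, $\E e^{D_T/T}\le(1-\frac1{4T})e^{D_0/T}+2$. It remains to iterate.
\end{proof}

\section{Local equilibrium}\label{sec:le}
We show that, most of the time, the variables $Z_a$ are determined by the location $b$ of the bulk. Put
\[
\hat Z_a:=c_*e^{b-a},\qquad
\cE:=\Big\{u\in\cR:\ \eps(u)\le1/L,\ \ \sup_a\big|H_a-e^{-\hat Z_a}\big|\le L^{-1/25}\Big\}.
\]

\begin{prop}\label{prop:le}
For $u\in\cG$ and $0\le s\le L^4-L^3$,
\[
L^{-3}\int_s^{s+L^3}\P_u(u_t\notin\cE)\,\dd t\le CL^{-1/12}.
\]
\end{prop}

\subsection{The dual test functions on regular fronts}
In the rest of the article $\psi=\psi_{L-K}$. We set
\[
\underline u(x):=\psi(x+2/L)\one_{\{x\ge0\}},\qquad\mathsf J:=[b-K^3,b+K^3].
\]

\begin{lem}\label{lem:static}
Let $u\in\cR$ and $\ell\in[L-k,L]$. Then $|b-m|\le CK^2$, and the following hold.
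\begin{enumerate}[(1)]
\item For $a\le b+2K^3$, $\ Z^\ell_a\ge c\vartheta e^{(b-a)\wedge(L/2)}$. For all $a$,
\[
H^\ell_a\,N\ip{u^2}{g^\ell_a}\le C(1+\log\vartheta)^2\vartheta^{-1}L^{-3}.
\]
\item $u\ge\underline u(\cdot-b)$, and $Z_a(\underline u(\cdot-b))=\hat Z_a(1+O(L^{-1/2}))$ for $a\in\mathsf J$.
\item $|H^{L-1}_{a+1}-H_a|\le CL^{-1/2}/(1+\hat Z_a)$ for $a\in\mathsf J$.
\item Assume $\eps(u)\le1/L$. Then $m=b+m(\phi)+O(L^{-1/3})$. Moreover, for $\ell\in\{L-1,L\}$ and $|a-b|\le2K^3$,
\[
H^\ell_a\,\big|L^3\Delta^\ell_a-\vartheta A^2(a-b)e^{b-a}\big|\le CL^{-1/5}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Since $u\ge c$ on $[b-1,b]$, we have $b\le X+C$. Also $m\le b+\int_b^\infty u\le b+\phi(0)(X-b)_++1$. Together these give $|b-m|\le C(1+D)$. In the rest of the proof we translate so that $a=0$, and we write $Z=Z^\ell_0$.

(1) Let $x$ be such that $W(x)\le L/8$ and $y:=x-W(x)\ge-L/16$. For $x'\in[y+L/8,y+L/4]$, the bound \eqref{harnack} gives $W(x')\le x'-y+1$, and so $u(x')\ge cLe^{y-x'}$. By \eqref{g}, $Ng^\ell(x')\ge c\vartheta L^{-2}e^{x'}$ on $[L/16,3L/4]$. As $g^\ell$ is non-decreasing, integration over $x'$ yields
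\[
Z\ge c\vartheta e^{y\wedge(L/2)} .
\]
The choice $x=b$ gives the first claim. If $Z\le L$, the same bound shows that
\[
W(x)\ge\min\big\{L/8,\ x-\log(C(1+Z)/\vartheta)\big\}\quad\text{for every }x.
\]
Consequently
\begin{equation}\label{upper}
u(x)\le C(1+Z)\vartheta^{-1}(1+x+\log\vartheta)e^{-x}+e^{-L/9}\qquad\text{if $x\ge0$ and $Z\le L$.}
\end{equation}
Since $Ng^\ell(x)\le C\vartheta L^{-3}xe^x$ for $x\ge0$, this implies
\[
N\ip{u^2}{g^\ell}\le C(1+Z)^2(1+\log\vartheta)^2\vartheta^{-1}L^{-3}+2Ze^{-L/9}.
\]
If $Z>L$, we use $N\ip{u^2}{g^\ell}\le Z$ instead. Multiplying by $e^{-Z}$ proves (1).

(2) For $b\le x\le b+L$, the bound \eqref{harnack} gives $W(x)\le x-b+2/L$. This is the first claim. By \eqref{g} and Lemma~\ref{lem:waves}-(2), for $x\in[2K^3,L-2K^3]$,
\[
Ng(x)\,\underline u(x-b)=A^2L^{-3}e^b\big((L/\pi)^2\sin^2(\pi x/L)+O(K^3L)\big).
\]
The other values of $x$ contribute $O(K^9L^{-3}e^b)$ to the integral. The second claim follows.

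(3) For $x\ge\sqrt L$ we have $g^{L-1}(x-1)=g^L(x)(1+O(L^{-1/2}))$. This follows from \eqref{g} if $x\le L-\sqrt L$, and from Lemma~\ref{lem:waves}-(1) otherwise. Let $Z'$ be the smaller of $Z^L_0$ and $Z^{L-1}_1$. If $Z'\le L$, then by \eqref{upper} the range $x\le\sqrt L$ contributes $O((1+Z')L^{-3/2})$ to each of them. Hence they differ by $O((1+Z')L^{-1/2})$. If $Z'>L$, both exponentials are at most $e^{-L/2-Z'/2}$. In both cases the claim follows, because $\hat Z_0\le CZ'$ by (1).

(4) By Lemma~\ref{lem:rigid}-(3), $u=\phi(\cdot-b)+O(L^{-1/2})$. Since $\int f(\phi)=2$, we get $\int_{\mathsf J}f(u)\ge2-CK^3L^{-1/2}$. As $I\le2+1/L$, the integral of $f(u)$ outside $\mathsf J$ is $O(K^3L^{-1/2})$. So is the integral of $|u-\one_{\{x<b\}}|$ outside $\mathsf J$. This gives the estimate on $m$.

For the last claim, the case $Z>L$ follows from (1) and \eqref{tails}. Let $Z\le L$, and cut the integral in $\Delta_0^\ell$ at $x=\frac14\log L$. Below this point, replace $u$ by $\phi(\cdot-b)$ and $L^3Nf(g^\ell(x))$ by $\vartheta Axe^x$. The error is $O(L^{-1/5})$. Above it, use \eqref{upper}, a bound which $\phi(\cdot-b)$ also satisfies since $e^b\le CZ$. We obtain
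\[
L^3\Delta^\ell_0=\vartheta A\Big(\phi(-b)-\int_0^\infty xe^x\phi(x-b)^2\dd x\Big)+O\big((1+Z)^2L^{-1/5}\big),
\]
and Lemma~\ref{lem:waves}-(5) ends the proof.
\end{proof}

We record three consequences of \eqref{tails} and Lemma~\ref{lem:static}-(1). Let $\ell\in\{L-1,L\}$ and
\[
\Upsilon_n(a):=(1+|a-m|)^n\big(|H^\ell_a-\one_{\{a>m\}}|+L^3H^\ell_a|\Delta^\ell_a|\big).
\]
Then
\begin{equation}\label{local}
\Upsilon_0\le C\ \text{ and }\int_{\R\setminus\mathsf J}\Upsilon_n\le C/L\ \text{ on }\cR,\qquad\quad
\int_\R\Upsilon_n\le C(L+D)^{n+4}\ \text{ on }\cS .
\end{equation}

\subsection{Proof of Proposition \ref{prop:le}}
Lemma~\ref{lem:static}-(2) bounds $Z_a$ from below. The opposite bound is obtained by computing the mean displacement of the front with two different dual waves.

Let $\bar\E$ and $\bar\P$ refer to $u_t$ under $\P_u$, with $t$ uniform in $[s,s+L^3]$. The event $\{u_t\notin\cR\}$ is negligible in all the expectations below. Indeed, its probability is at most $L^{-100}$, the moments of $D_t/L^4$ are bounded by Lemma~\ref{lem:rough}, and \eqref{local} applies.

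The last claim of Lemma~\ref{lem:rough}, applied at time $s$, gives $\bar\E\,\eps\le CL^{-2}$. Since $\eps\ge0$ on $\cR$, the event $\Omega:=\{u_t\in\cR,\ \eps(u_t)\le1/L\}$ satisfies $\bar\P(\Omega^c)\le C/L$.

Take $P(a)=a$ in \eqref{dynkin}. For $\ell\in\{L-1,L\}$ this reads
\[
\E_u\big[F_P^\ell(u_{s+L^3})-F_P^\ell(u_s)\big]=L^3\big(v_\ell+\bar\E\,G^\ell_P\big).
\]
By Lemma~\ref{lem:static}-(3) and \eqref{local}, $F_P^{L-1}-F_P^L=1+O(L^{-1/3})$ on $\cR$. Subtracting the two identities, we get
\[
L^3\,\bar\E\big[G_P^{L-1}-G_P^L\big]=L^3(v_L-v_{L-1})+O(L^{-1/3})=2\pi^2+O(L^{-1/3}).
\]
On $\cR$ we have $L^3|G^\ell_P|\le CK^3$. On $\Omega$, substitute $a+1$ for $a$ in $G_P^{L-1}$ and use Lemma~\ref{lem:static}-(3),(4). This gives
\[
L^3\big(G_P^{L-1}-G_P^L\big)=\int_{\mathsf J}H_aA^2e^{b-a}\dd a+O(L^{-1/6})=2\pi^2\int_{\mathsf J}H_a\hat Z_a\,\dd a+O(L^{-1/6}).
\]
Since $\int_\R e^{-\hat Z_a}\hat Z_a\dd a=1$, we deduce that
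\[
\bar\E\Big[\one_\Omega\int_{\mathsf J}\big(e^{-\hat Z_a}-H_a\big)\hat Z_a\,\dd a\Big]=O(L^{-1/6}).
\]
By Lemma~\ref{lem:static}-(2), $H_a\le e^{-\hat Z_a}+CL^{-1/2}e^{-\hat Z_a/2}$ on $\mathsf J$. So the last estimate also holds with the absolute value of the integrand. By Markov's inequality, outside an event of $\bar\P$-probability $CL^{-1/12}$, the event $\Omega$ occurs and
\[
\int_{\mathsf J}|H_a-e^{-\hat Z_a}|\hat Z_a\dd a\le L^{-1/12}.
\]
In the variable $z=\hat Z_a$, this is an $L^1$ distance between a non-increasing $[0,1]$-valued function and the $1$-Lipschitz function $e^{-z}$. It is taken over the interval $[c_*e^{-K^3},c_*e^{K^3}]$. The uniform distance between the two functions on $(0,\infty)$ is therefore $O(L^{-1/24})$, and $u_t\in\cE$. \qed

\section{Extinction of discrepancies and mixing}\label{sec:mixing}
\begin{theo}\label{thm:mixing}
For all large $N$, the shape process has a unique stationary law $\Pi$, and $\int e^{D/T}\dd\Pi\le16T$. Let $\beta(t):=\int\|\mathsf P_t(u,\cdot)-\Pi\|_{\rm TV}\,\Pi(\dd u)$.
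\begin{enumerate}[(i)]
\item For every shape $u$ and all $t\ge0$, $\ \|\mathsf P_t(u,\cdot)-\Pi\|_{\rm TV}\le Ce^{D(u)/T}e^{-ct/L^{14}}$.
\item For every $r$ and all $t\ge3(L\log L)^3$, $\ \beta(t)\le C_rL^{-r}$.
\end{enumerate}
\end{theo}
The existence of a stationary shape is due to Mueller and Sowers \cite{MS}. The point of the theorem is the rates. In this section we put $\tau:=2L^3\log L$.

\subsection{A barrier behind the front}
Let $\lambda(t):=v_{L-k}t-2k$, and consider the event
\[
\cA_s:=\big\{u_s\in\cE,\text{ and }u_{s+t}\ge3/4\text{ on }(-\infty,b(u_s)+\lambda(t)]\text{ for all }t\in[0,\tau]\big\}.
\]
\begin{lem}\label{lem:barrier}
Uniformly in $u\in\cG$, $\ L^{-3}\int_0^{L^3}\P_u(\cA_s^c)\dd s\to0$ as $N\to\infty$.
\end{lem}
\begin{proof}
Let $s$ be uniform in $[0,L^3]$, and put $a_t:=b(u_s)+v_{L-k}t$. The following three events have probability $1-o(1)$.
\begin{enumerate}[(a)]
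\item $u_s\in\cE$, and $u_{s+j}\in\cE$ for all but at most $L^3/K^2$ integers $j\in[0,\tau]$.
\item All the times $s+j$, with $j\in[0,\tau]$ an integer, are $(L-K)$-accurate.
\item $H^{L-k}_{a_t}(u_{s+t})\le1/2$ for all $t\le\tau$.
\end{enumerate}
Indeed, (a) follows from Proposition~\ref{prop:le} and Markov's inequality, and (b) from Lemma~\ref{lem:noise}. For (c) we use Lemma~\ref{lem:mart} and Lemma~\ref{lem:static}-(1), with $\vartheta=e^k$. If $u_s\in\cR$, the nonnegative process in (c) starts below $\exp(-ce^k)$. Its drift is at most $Ck^2e^{-k}L^{-3}$ while $u_{s+t}\in\cR$, and at most $1$ otherwise. The maximal inequality applies, because $k^2e^{-k}\log L\to0$.

Assume that (a), (b) and (c) hold. By \eqref{g}, $g^{L-k}\le Cg^L(\cdot+k)$. So (c) gives $Z_{a_t-k}(u_{s+t})\ge c$. When $u_{s+j}\in\cE$, it follows that $b_j:=b(u_{s+j})\ge a_j-k-C$. At such a time, Lemma~\ref{lem:static}-(2) and Lemma~\ref{lem:rigid}-(3) also give
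\[
u_{s+j}\ge0.9\,\psi(\cdot-b_j+1)\quad\text{on }\R.
\]
We propagate this bound. For $\alpha\in[1/2,1]$, the function $\alpha\psi(x-v_{L-K}t)$ is a subsolution of the noiseless equation. With $\delta=L^{-10}$, Lemma~\ref{lem:waves}-(3) yields
\[
\big((1-\delta)\alpha\psi-\delta e^{-(L-K)}\big)_+\ge(1-2\delta)\,\alpha\,\psi(\cdot+C\delta).
\]
By (b) and induction over unit time steps, for $j\le t\le(j+L^3)\wedge\tau$,
\[
u_{s+t}\ge0.8\,\psi\big(\cdot-b_j-v_{L-K}(t-j)+2\big)-\delta .
\]
By (a), every $t\le\tau$ is preceded by such a $j$ with $t-j\le L^3/K^2+1$. As $v_{L-k}-v_{L-K}\le CK/L^3$, we get $u_{s+t}\ge3/4$ to the left of $a_t-k-C$. Hence $\cA_s$ occurs.
\end{proof}

\subsection{A supersolution of the dual equation}
\begin{lem}\label{lem:couple}
Let $u,u'\in\cE$ satisfy $b(u)=b(u')=0$, and let $\bar u:=u\vee u'$. The laws at time $\tau-L^3$ of the solutions started from $u$ and from $\bar u$ are at total variation distance at most $\P_u(\cA_0^c)+o(1)$, uniformly in $u$ and $u'$.
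\end{lem}
\begin{proof}
We use the coupling given by the stepping stone model with three types, whose frequencies are $u$, $d:=\bar u-u$ and $1-\bar u$:
\begin{align*}
\partial_tu&=\partial_x^2u+f(u)+\sqrt{2/N}\,\big(\sqrt{ud}\,\dot{\mathcal W}_1+\sqrt{u(1-\bar u)}\,\dot{\mathcal W}_2\big),\\
\partial_t\bar u&=\partial_x^2\bar u+f(\bar u)+\sqrt{2/N}\,\big(\sqrt{u(1-\bar u)}\,\dot{\mathcal W}_2+\sqrt{d(1-\bar u)}\,\dot{\mathcal W}_3\big).
\end{align*}
The three noises are independent. The coefficients are bounded and continuous on the triangle $0\le u\le\bar u\le1$, and they are tangent to each of its sides. A weak solution with values in the triangle is thus obtained, as for \eqref{spde}, as a limit point of lattice systems. See Durrett and Fan \cite{DF} for the same noise. Each of $u$ and $\bar u$ solves \eqref{spde}. The discrepancy $d$ has reaction term $(1-2u-d)d$ and a noise of variance $2f(d)/N$.

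Let $\sigma$ be the first time at which $u_t\ge3/4$ fails somewhere on $(-\infty,\lambda(t)]$. Then $\P(\sigma<\tau)\le\P_u(\cA_0^c)$. We show that on $\{\sigma\ge\tau\}$, outside an event of probability $o(1)$, the function $d$ vanishes at a fixed time smaller than $\tau-L^3$. This suffices, since the distance between the two laws does not increase with time.

\textbf{Step 1: the dual inequality.} For a deterministic function $w_t(x)\in[0,1]$, the drift of $1-e^{-N\ip{d_t}{w_t}}$ is
\begin{equation}\label{dualineq}
Ne^{-N\ip dw}\Big(\ip d{\partial_tw+w''+(1-2u)w-w^2}-\ip{d^2}{f(w)}\Big).
\end{equation}
For $\ell\in[L/2,L]$, with $\mu$ and $\omega$ attached to $\ell$, define
\[
\varpi_\ell(z):=\begin{cases}1,&z\le1,\\
\min\{1,\ e^{2-\mu z}\omega^{-1}\sin\omega z\},&1\le z\le\ell-2,\\
\varpi_\ell(\ell-2)\,e^{-2(z-\ell+2)},&z\ge\ell-2.\end{cases}
\]
This function is continuous and its two corners are concave. Indeed, at $\ell-2$ its logarithmic derivative drops from $-3/2+o(1)$ to $-2$.

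Let $w_t(x)=\varpi_\ell(R_t-x)$, where $R$ moves at speed $v_\ell$, and suppose that
\begin{equation}\label{constraint}
R_t-\ell+2\le\lambda(t).
\end{equation}
Before $\sigma$, we then have $\partial_tw+w''+(1-2u)w-w^2\le0$ as a measure. This is clear where $w=1$. On the sine part, $\partial_tw+w''+w=0$. On the exponential part, $\partial_tw+w''=(4-2v_\ell)w$ and $1-2u\le-1/2$. So \eqref{dualineq} is nonpositive.

\textbf{Step 2: shortening the wave.} For $z\ge1$ we have $\varpi_\ell(z)\asymp e^{-z}\min\{z,\nu(\ell-z)\}$, where $\nu(y):=1+y$ for $y\ge0$ and $\nu(y):=e^y$ for $y\le0$. Hence there is a constant $C_4$ such that
\[
\varpi_{\ell'}(\cdot+C_4)\le\varpi_\ell\qquad\text{for }L/2\le\ell'\le\ell\le L .
\]
Let $\ell_j:=L-2^{j+1}k$ for $0\le j\le J$, where $J$ is the last index with $\ell_j\ge L/2$. Put $t_1:=(J+1)L^3$, and note that $t_1+2\le\tau-L^3$. During the stage $[jL^3,(j+1)L^3)$ we use the function of Step~1 with $\ell=\ell_j$. We start from $R_0:=\lambda(0)+\ell_0-2$, and we add $C_4$ to $R$ at each change of stage. Thus $w$ only jumps downwards.

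During stage $j$, the difference $\lambda-R$ grows at rate
\[
v_{L-k}-v_{\ell_j}\ge2\pi^2(2^{j+1}-1)kL^{-3}.
\]
At the end of the stage, $R-\ell$ increases by $C_4+2^{j+1}k$, which is less than what has been gained. So \eqref{constraint} holds up to time $t_1$. Moreover $2^{J+1}k>L/4$. During the second half of the last stage, we therefore have $R_t\le\lambda(t)$, and $w_t=1$ on $[\lambda(t),\infty)$.

We next bound the initial value. By Lemma~\ref{lem:static}-(2), $d_0=(u'-u)_+\le u'-\underline u$. Since $u'\in\cE$, this gives
\[
N\ip{d_0}g\le Z_0(u')-Z_0(\underline u)\le CL^{-1/25}.
\]
As $R_0=L-4k-2$, the estimate \eqref{g} shows that $w_0\le Cke^{4k}g$ on $[1,\infty)$. Also $N\int_{-\infty}^1w_0\le Cke^{4k}L^{-3}$. Hence $N\ip{d_0}{w_0}\le L^{-1/26}$.

The process $1-e^{-N\ip{d_t}{w_t}}$, stopped at $\sigma\wedge t_1$, is a nonnegative supermartingale. So, with probability $1-o(1)$,
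\begin{equation}\label{small}
N\ip{d_t}{w_t}\le L^{-1/30}\qquad\text{for all }t<\sigma\wedge t_1 .
\end{equation}

\textbf{Step 3: extinction.} Let $Y_t:=N\int d_t$. This process has drift $N\ip d{1-2u-d}\le Y$, and its bracket grows at rate $2N\int f(d)$. We have $Y_t\le N(X(\bar u_t)-m(u_t))$, which by Lemma~\ref{lem:rough} is w.o.p.\ at most $NL^4$ up to time $\tau$.

Consider the second half of the last stage. Before $\sigma$, and as long as \eqref{small} holds, the drift of $Y$ is at most $-Y/2+2L^{-1/30}$. This half-stage lasts $L^3/2$. By Gronwall's and Markov's inequalities, $Y_{t_1}\le L^{-1/31}$ on $\{\sigma\ge\tau\}$, outside an event of probability $o(1)$.

Assume this bound, so that the conditional mean of $Y_{t_1+1}$ is $o(1)$. By Lemmas~\ref{lem:rough} and~\ref{lem:noise}, w.o.p.\ the time $t_1$ is accurate for both $u$ and $\bar u$. Then $d_{t_1+t}\le e^2P_td_{t_1}+2L^{-10}\le1/2$ for $t\in[1,2]$. As long as $\sup d\le1/2$, the bracket of $Y$ grows at rate at least $Y$.

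Let $y$ solve $y'=y^2/2-y$ on $[1,2]$, with a large terminal value $y(2)$. The process $\exp(-y(t)Y_{t_1+t})$, stopped when $\sup d$ exceeds $1/2$, is a submartingale. Run backwards, $y$ comes down from infinity: $y(1)\le C$, whatever $y(2)$ is. Letting $y(2)\to\infty$, we find that $Y_{t_1+2}=0$ outside a further event of probability $o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:mixing}}
We first show that
\begin{equation}\label{doeblin}
\|\mathsf P_\tau(u,\cdot)-\mathsf P_\tau(u',\cdot)\|_{\rm TV}\le1/2\qquad\text{for all shapes }u,u'\in\cG .
\end{equation}
By Lemma~\ref{lem:barrier}, there is $s\le L^3$ such that $\P_u(\cA_s^c)+\P_{u'}(\cA_s^c)=o(1)$. By the Markov property, at time $s$ each of the two solutions lies with probability $1-o(1)$ in the set
\[
\cE^*:=\{h\in\cE:\P_h(\cA_0^c)\le1/10\}.
\]
Take two elements of $\cE^*$ and translate them so that $b=0$. Lemma~\ref{lem:couple} compares each of them with their maximum. So the laws of their shapes after time $\tau-L^3$ are within $1/5+o(1)$ of each other. This proves \eqref{doeblin}.

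(i) We follow \cite{HM}. Let $V$ and $T_1$ be as in Corollary~\ref{cor:good}. For two shapes, put
\[
S:=V(u)+V(u'),\qquad\mathsf d(u,u'):=\one_{\{u\ne u'\}}(1+S/40).
\]
Consider a maximal coupling of $\mathsf P_{2T_1}(u,\cdot)$ and $\mathsf P_{2T_1}(u',\cdot)$, with $u\neq u'$. If $S\ge8$, Corollary~\ref{cor:good}-(2) bounds the mean of $\mathsf d$ by $1+(S/2+2)/40\le0.96\,\mathsf d(u,u')$. If $S<8$, both widths are at most $L^7$. By Corollary~\ref{cor:good}-(1) and \eqref{doeblin}, the coupling then fails with probability at most $3/4$, and the mean of $\mathsf d$ is at most $3/4+6/40=0.9$.

Thus $\mathsf P_{2T_1}$ is a strict contraction for the total variation distance weighted by $1/2+V/40$. Its fixed point $\Pi$ satisfies $\int V\dd\Pi\le2$. Each $\mathsf P_t$ commutes with $\mathsf P_{2T_1}$, and it preserves the integrability of $V$ by Lemma~\ref{lem:rough}. Hence $\Pi$ is stationary. Since $T_1\asymp L^{14}$, we obtain (i), and uniqueness follows.

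(ii) Under $\Pi$, w.o.p.\ $D\le L^7$. By Corollary~\ref{cor:good}-(1) and stationarity,
\begin{equation}\label{PiG}
\Pi(\cG^c)\le C_rL^{-r}\qquad\text{for every }r.
\end{equation}
Start two copies from independent samples of $\Pi$, and couple them maximally over successive intervals of length $\tau$. Each copy is stationary. So \eqref{doeblin} gives $\beta(j\tau)\le2^{-j}+2j\,\Pi(\cG^c)$. Take $j=\lceil K\rceil$, and note that $\beta$ is non-increasing. \qed

\section{The cumulants of the position}\label{sec:cumulants}
\begin{theo}\label{thm:cumulants}
There is $N_0$ such that, for all $N\ge N_0$, $n\ge2$ and $u_0\in\cS$, the limit
\[
\kappa_n^N:=\lim_{t\to\infty}t^{-1}\kappa_n\big(m(u_t)\big)
\]
exists and does not depend on $u_0$. For each $n\ge2$, as $N\to\infty$,
\[
\kappa_n^N=\frac{2\pi^2\,n!\,\zeta(n)}{\log^3N}\Big(1+O\big((\log N)^{-1/(28n)}\big)\Big).
\]
In particular, as $t\to\infty$, $(m(u_t)-\E m(u_t))/\sqrt t$ converges in law to a centred Gaussian variable whose variance satisfies $\kappa_2^N\sim2\pi^4/(3\log^3N)$.
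\end{theo}

\subsection{Moments over moderately long times}
In this subsection $u_0$ has law $\Pi$. We put $\bar m_t:=m(u_t)-v_Lt$, so that $\bar m_0=0$.

\begin{prop}\label{prop:moments}
One has $\bar m_t\prec1+t/L^3$. For $n\ge2$ and $J\ge1$,
\[
\kappa_n(\bar m_{JL^3})=2\pi^2n!\,\zeta(n)\,J+O\big(L^{-1/27}J^n\big).
\]
\end{prop}
\begin{proof}
Let $\mathsf e$ be a standard exponential variable, and let $\xi:=\log(c_*/\mathsf e)$. Then $a\mapsto e^{-\hat Z_a}$ is the distribution function of $b+\xi$, and its density is $\hat Z_ae^{-\hat Z_a}$. Define two operators on polynomials by
\[
\mathcal KP(x):=\E\,P\big(x-m(\phi)+\xi\big),\qquad
\mathcal MP(x):=2\pi^2\,\E\big[\xi\,P'\big(x-m(\phi)+\xi\big)\big].
\]
Both are power series in $\partial_x$, and $\mathcal K$ is invertible. Since $\E e^{s\xi}=c_*^s\,\Gamma(1-s)$, we have $\mathcal M=\Lambda(\partial_x)\mathcal K$, where
\begin{equation}\label{Lambda}
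\Lambda(s):=2\pi^2s\Big(\log c_*-\frac{\Gamma'(1-s)}{\Gamma(1-s)}\Big)=\Lambda'(0)\,s+2\pi^2\sum_{n\ge2}\zeta(n)s^n .
\end{equation}

Let $P$ have degree $j\ge1$. Expanding $P'$ around $m$, we can write
\begin{equation}\label{err}
|F_P-\mathcal KP(m)|+|L^3G_P-\mathcal MP(m)|\le C_P(1+|m|)^{j-1}\,\mathsf{err}_j(u),
\end{equation}
where $\mathsf{err}_j$ depends only on the shape. By \eqref{local}, $\mathsf{err}_j$ is at most $C(L+D)^{j+4}$ on $\cS$, and at most a power of $K$ on $\cR$.

On $\cE$ it is $O(L^{-1/26})$. To see this, restrict the integrals to $\mathsf J$ by \eqref{local}. By Lemma~\ref{lem:static}-(4), replace $L^3\Delta_a$ by $2\pi^2(a-b)\hat Z_a$. Then replace $H_a$ by $e^{-\hat Z_a}$, using
\[
|H_a-e^{-\hat Z_a}|\le\min\{L^{-1/25},e^{-\hat Z_a/2}\}\quad\text{on }\mathsf J.
\]
Finally, replace $b$ by $m-m(\phi)$.

By Proposition~\ref{prop:le} and \eqref{PiG}, $\Pi(\cE^c)\le CL^{-1/12}$. Also $\cG\subset\cR$, and $D$ has the exponential moment given in Theorem~\ref{thm:mixing}. Under $\Pi$ we thus have
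\[
\mathsf{err}_j\prec1,\qquad\|\mathsf{err}_j\|_2\le CL^{-1/26}.
\]

Apply \eqref{dynkin} to $P=\mathcal K^{-1}x^j$. Since $m(U_t)=\bar m_t$, we get
\begin{equation}\label{rec}
\Big|\E\,\bar m_t^j-L^{-3}\!\int_0^t\E\big[(\Lambda(\partial_x)x^j)(\bar m_s)\big]\dd s\Big|
\le C\Big(1+\frac t{L^3}\Big)\sup_{s\le t}\E\big[(1+|\bar m_s|)^{j-1}\mathsf{err}_j(u_s)\big].
\end{equation}
The polynomial $\Lambda(\partial_x)x^j$ has degree at most $j-1$. For even $j$, the quantity $y:=\sup_{s\le t}\E(1+|\bar m_s|)^j$ is finite by Lemma~\ref{lem:rough}. H\"older's inequality in \eqref{rec} gives $y\le C_\eta L^\eta(1+t/L^3)y^{1-1/j}$. This is the first claim.

By the Cauchy--Schwarz inequality, the right-hand side of \eqref{rec} is now $O(L^{-1/27}J^j)$ for $t\le JL^3$. The derivatives at $s=0$ of $\exp(tL^{-3}\Lambda(s))$ satisfy the same triangular system with no error. By induction on $j$,
\[
\E\,\bar m_t^j=\frac{\dd^j}{\dd s^j}\Big|_{s=0}e^{tL^{-3}\Lambda(s)}+O\big(L^{-1/27}J^j\big),\qquad t\le JL^3 .
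\]
The $n$-th cumulant is a polynomial of weight $n$ in the moments. So the second claim follows from \eqref{Lambda}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cumulants}}
Start first from $\Pi$, and let $Y_i:=\bar m_{(i+1)L^3}-\bar m_{iL^3}$. This sequence is stationary, and we extend it to $i\in\mathbb Z$. By Proposition~\ref{prop:moments}, $Y_0\prec1$.

We use a classical bound on the joint cumulants of a mixing sequence, see e.g.\ \cite{SS}. Let $i_1\le\dots\le i_n$, and let $h\ge1$ be the largest gap between consecutive indices. Then
\begin{equation}\label{joint}
|\kappa(Y_{i_1},\dots,Y_{i_n})|\le C\,\|Y_0\|_{2n}^n\,\beta\big((h-1)L^3\big)^{1/2}.
\end{equation}
Indeed, split the variables into two groups at this gap. By the Markov property, their joint law is within $\beta((h-1)L^3)$, in total variation, of the law which makes the two groups independent. Under the latter law the joint cumulant vanishes. The mixed moments under the two laws are compared by the Cauchy--Schwarz inequality.

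By Theorem~\ref{thm:mixing},
\[
\sum_{h\ge1}h^n\beta\big((h-1)L^3\big)^{1/2}\prec1 .
\]
Here we use $\beta\le1$ for $h\le K^2$, part (ii) for $K^2<h\le L^{12}$, and part (i) for $h>L^{12}$. We may therefore define
\[
L^3\kappa_n^N:=\sum_{i_2,\dots,i_n\in\mathbb Z}\kappa(Y_0,Y_{i_2},\dots,Y_{i_n}).
\]
Let $J\ge1$ be an integer, and expand $\kappa_n(Y_0+\dots+Y_{J-1})$ by multilinearity. A pattern of indices of diameter $\delta$ occurs $(J-\delta)_+$ times. There are $O(h^{n-1})$ patterns with largest gap $h$, and their diameter is at most $nh$. Hence, uniformly in $J$,
\[
\big|\kappa_n(\bar m_{JL^3})-JL^3\kappa_n^N\big|\prec1 .
\]
Comparing with Proposition~\ref{prop:moments}, we find that for every $\eta>0$,
\[
L^3\kappa_n^N=2\pi^2n!\,\zeta(n)+O\big(L^\eta J^{-1}+L^{-1/27}J^{n-1}\big).
\]
The choice $J=\lceil L^{1/(27n)}\rceil$ gives the announced asymptotics, because $L=\log N+O(\log\log N)$.

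It remains to identify $\kappa_n^N$ with the limit for a given $u_0\in\cS$. Fix $N$ large enough for Corollary~\ref{cor:good}-(2) and Theorem~\ref{thm:mixing}-(i) to hold. This requirement does not depend on $n$. By that corollary and Lemma~\ref{lem:rough}, $\sup_t\E e^{D_t/T}<\infty$. By Lemma~\ref{lem:rough} again, the increments of $m$ over intervals of length at most $L^3$ have bounded moments of all orders.

Cut $[0,t]$ into blocks of length $L^3$ and one shorter block. By Theorem~\ref{thm:mixing}-(i), the joint cumulants of the corresponding increments satisfy a bound like \eqref{joint}, with exponential decay in $h$, uniformly in $i_1$ and $t$. The terms involving the shorter block thus have a bounded sum. For a fixed pattern of indices, the joint cumulant converges to its stationary value as $i_1\to\infty$, by convergence in total variation and uniform integrability. Dominated convergence gives $\kappa_n(m(u_t))/t\to\kappa_n^N$. The central limit theorem follows by the method of moments. \qed

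\appendix
\section{Analytical study of the waves and of the noise}
\subsection{Proof of Lemma \ref{lem:waves}}\label{app:waves}
On $(-\infty,0]$, the pair $(\psi,\psi')$ runs along the unstable manifold of the saddle $(1,0)$, which depends smoothly on the speed. There $|\psi'|\asymp1-\psi$ and $|\psi-\phi|\le C\omega^2$. Up to the first zero,
\begin{equation}\label{psiprime}
-\psi'(x)=\int_{-\infty}^xe^{-v_\ell(x-y)}f(\psi(y))\dd y .
\end{equation}
So $\psi$ decreases. For $x\ge0$ we get $-\psi'\ge c\psi$, whence $\psi(x)\le e^{-cx}$.

The function $h:=e^{\mu x}\psi$ solves $h''+\omega^2h=\gamma$, where $\gamma:=\psi h=e^{-\mu x}h^2$. Therefore
\begin{equation}\label{volterra}
h(x)=\int_{-\infty}^x\frac{\sin\omega(x-y)}{\omega}\,\gamma(y)\dd y .
\end{equation}
The same holds for $h_0:=e^x\phi$ and $\gamma_0:=e^x\phi^2$, with the kernel $x-y$. It gives
\[
h_0(r)-\int_r^\infty(y-r)\gamma_0(y)\dd y=\int_\R(r-y)\gamma_0(y)\dd y=Ar,
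\]
which is (5). It also gives $h_0\asymp1+x$ for $x\ge0$.

Gronwall's lemma in \eqref{volterra} yields $h\le C(1+x)$ for $x\ge0$. Hence $\gamma\le Ce^{-3|x|/4}$, and likewise for $\gamma_0$. Subtracting the two equations and applying Gronwall's lemma again, we get
\[
|h-h_0|\le C\omega^2(1+x)^3\ \text{ for }x\ge0,\qquad|\gamma-\gamma_0|\le C\omega^2e^{-|x|/2},
\]
up to the first zero. Now expand the sine in \eqref{volterra}, and use $\int\gamma_0=A$ and $\int y\gamma_0=0$. For $0\le x\le z_\ell$,
\[
h(x)=\big(A+O(\omega^2)\big)\frac{\sin\omega x}{\omega}+O(\omega^2+e^{-x/2}),\qquad
h'(x)=A\cos\omega x+O(\omega^2+e^{-x/2}).
\]
Hence $z_\ell=\ell+O(\omega^2)$ and $A_\ell:=-h'(z_\ell-)=A+O(\omega^2)$. This proves (1).

Solving the equation for $h$ backwards from $z_\ell$, with $y=z_\ell-x$, we get
\[
h(x)=A_\ell\frac{\sin\omega y}{\omega}+\int_0^y\frac{\sin\omega r}{\omega}\,\gamma(x+r)\dd r .
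\]
This gives the expansion in (2). The two-sided bound follows from it for $x\ge C$, and from (1) for $x\le C$.

Inserting that bound in \eqref{psiprime} gives $|\psi'|\asymp e^{-x}\min(1+x,1+y)$ on $[0,z_\ell)$. Integrating the differential equation gives $\int f(\psi)=v_\ell+|\psi'(z_\ell-)|$. This proves (3).

For (4), the function $\chi=\psi''/\psi'$ satisfies $\chi'=-\chi^2-v_\ell\chi-f'(\psi)$. Differentiating once more, we find $(\chi'\psi'^2e^{v_\ell x})'=2\psi'^3e^{v_\ell x}$. Since $\chi'$ is bounded near $-\infty$,
\[
-\chi'(x)=2\big(e^{\mu x}\psi'(x)\big)^{-2}\int_{-\infty}^x|\psi'(y)|^3e^{v_\ell y}\dd y .
\]
This is at least $c\ell^{-2}$ for $x\ge0$, and at least $c|\psi'(x)|$ for $x\le0$. In particular $|\psi'|$ is log-concave. So is $\psi(x)=\int_x^{z_\ell}|\psi'|$, and thus $\psi/|\psi'|$ and $\psi^2/|\psi'|$ are non-increasing. \qed

\subsection{Proof of Lemma \ref{lem:noise}}\label{app:noise}
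Let $\mathsf g_t$ be the heat kernel, and put
\[
\Xi_t(x):=\sqrt{2/N}\int_0^t\!\!\int\mathsf g_{t-s}(x-y)\sqrt{f(u_s(y))}\,\mathcal W(\dd s,\dd y).
\]
The difference $E_t:=u_t-Q_tu_0$ satisfies
\begin{equation}\label{duhamel}
|E_t|\le|\Xi_t|+\int_0^tP_{t-s}|E_s|\dd s .
\end{equation}

(1) Stop the integrand of $\Xi$ when $\int_0^tI$ reaches $L^{20}$. We use the factorisation method \cite{DKZ}. It gives $\Xi_t=c\int_0^t(t-s)^{-7/8}P_{t-s}\tilde\Xi_s\dd s$, where $\tilde\Xi$ is defined like $\Xi$ with the kernel $t^{-1/8}\mathsf g_t$. Since $f\le1/4$, the bracket of the integral defining $\tilde\Xi_s(x)$ is at most $C/N$. The integral of this bracket over $(s,x)\in[0,2]\times\R$ is at most $CL^{20}/N$. By the Burkholder--Davis--Gundy inequality,
\[
\E\|\tilde\Xi\|^{100}_{L^{100}([0,2]\times\R)}\le CL^{20}N^{-50}.
\]
As $1/8-3/200>1/20$, this $L^{100}$ norm controls the supremum and the $1/20$-H\"older seminorm of $\Xi$ on $[0,2]\times\R$. Both are therefore at most $N^{-1/3}$ w.o.p. By \eqref{duhamel}, $\sup|E|\le CN^{-1/3}$, which proves (1). On the same event, $u$ is $1/20$-H\"older on $[1,2]\times\R$ with constant $C$. The same is true of $(t,x)\mapsto Q_tu_0(x)$.

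(2) By Lemma~\ref{lem:rough}, w.o.p.\ $\int_0^2I\le L^{20}$, so the conclusions above hold. Let $\ell=L-K$, $q:=L^2$ and $h_t:=P_tu_0+e^{-\ell}$. Put
\[
S:=\sup_{t\le2,\,x}\frac{\|u_t(x)\|_q}{h_t(x)}<\infty,\qquad\delta:=(qe^\ell/N)^{1/2}=L^{5/2}e^{-K/2}.
\]
We have $\mathsf g_t^2\le Ct^{-1/2}\mathsf g_t$ and $P_{t-s}h_s=h_t$. The Burkholder--Davis--Gundy inequality, with constant $C\sqrt q$, and Minkowski's inequality give
\[
\|\Xi_t(x)\|_q\le C\big(qSh_t(x)/N\big)^{1/2}\le C\delta\sqrt S\,h_t(x).
\]
By \eqref{duhamel}, the same bound holds for $E_t(x)$. Hence $S\le C+C\delta\sqrt S$, and so $S\le C$. Since $P_tu_0\le Q_tu_0$, Markov's inequality shows that for each $(t,x)$,
\[
\P\Big(|E_t(x)|>\tfrac12L^{-10}\big(Q_tu_0(x)+e^{-\ell}\big)\Big)\le e^{-L^2}.
\]

We now make this uniform over $[1,2]\times\R$. Let $R:=X(u_0)+100L$. There are three regions.

Where $Q_tu_0\ge1/2$, the bound on $\sup|E|$ suffices.

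On $[R,\infty)$, the masses of $u_t$ and of $Q_tu_0$ are at most $e^{-99L}$, w.o.p.\ by Lemma~\ref{lem:rough}. By H\"older continuity, both functions are at most $N^{-4}$ there.

The remaining region is covered by the points of a grid of mesh $N^{-40}$ at which $x\le R$ and $Q_tu_0(x)\le3/4$. The function $Q_tu_0$ is Lipschitz, and $\int_{-\infty}^R(1-Q_tu_0)\le D(u_0)+CL$. So there are at most $N^C$ such points, and a union bound applies to them. Between grid points, H\"older continuity adds an error $O(N^{-2})$, which is negligible compared with $L^{-10}e^{-\ell}$. \qed

\end{document}
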